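\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prg}[thm]{}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{thm}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
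\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fT}{\mathfrak T}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\angles}[1]{\langle#1\rangle}

\begin{document}

\title{Explicit Ribet isogenies and component groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of the Shimura curve over $\Q$ of discriminant $D$. Ribet proved that $J$ is a quotient of $J_0(D)$, but his proof produces no map. We show that $\Hom(J_1(D),J)$ is canonically the Lie algebra of the N\'eron model of $J$. Abelian surfaces with quaternionic multiplication then give homomorphisms by a closed formula, and these generate the group. We deduce that in square-free level Ribet's isogeny is induced by a correspondence whose degrees are polynomial in the level. We also bound the product of the orders of the component groups of a semi-stable modular abelian variety with maximal endomorphism ring by a power of its conductor, with an exponent independent of the dimension.
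\end{abstract}

\maketitle

\section{Introduction}

Let $N=DM$ be a square-free integer, where $D>1$ has an even number of prime factors. Let $X_0^D(M)$ be the Shimura curve over $\Q$ of discriminant $D$ and level $M$, and let $J_0^D(M)$ be its Jacobian. A \textit{Ribet isogeny} is an isogeny over $\Q$ from the $D$-new quotient of $J_0(N)$ to $J_0^D(M)$. Such isogenies exist by \cite{RibetIsog}. The proof compares Tate modules and appeals to Tate's conjecture, so it says nothing about the isogeny itself.

\begin{question}\label{qMain}
Can one write down a Ribet isogeny? Is there one which is induced by a correspondence between $X_0(N)$ and $X_0^D(M)$ whose degrees are bounded by a fixed power of $N$?
\end{question}

In Section \ref{sShimura} we show that the answer to both parts is Yes. The first part goes back to Ogg \cite{Ogg}, who proposed a kernel for the isogeny when $D$ is a product of two primes, one of them small. His proposal was studied at particular levels by Gonz\'alez and Molina \cite{GM} and by Klosin and Papikian \cite{KP}. Helm \cite{Helm} described the homomorphisms between these Jacobians in terms of character groups, away from the Eisenstein primes. As far as we know, no formula for an isogeny was available in general. Nor was a polynomial bound: the constants in general isogeny estimates such as \cite{GR} grow faster than exponentially with the dimension, which here is roughly $N$.

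The answer is simplest when $M=1$. Write $J=J_0^D(1)$. Let $F$ be a number field, let $\sS$ be an abelian surface over $\cO_F$ with multiplication by a maximal order of discriminant $D$, and let $\nu\in\wedge^2\Lie(\sS)$. A differential $\omega$ on the Shimura curve is a modular form of weight $2$, so it has a value $\omega(\sS,\nu)\in F$. We prove that there is a homomorphism $\psi:J_1(D)\to J$ over $\Q$ such that, for all $\omega$,
$$
\psi^\ast\omega=\sum_{n\geq 1}\Tr_{F/\Q}\big((T_n\omega)(\sS,\nu)\big)\,q^n\,\frac{dq}{q}.
$$
These homomorphisms generate $\Hom(J_1(D),J)$, and a general one is surjective; see Theorem \ref{thmQM}. No prime has to be inverted. For a prime $r\nmid D$, the map $(T_r-r-1)\psi$ factors through $J_0(D)$. The following example shows why an exact statement involves $J_1$.

\begin{example}
Let $E=X_1(11)$. The N\'eron differential of $E$ is $\pm f\,dq/q$, where $f$ is the newform of level $11$. The parametrization of $E$ which pulls it back to $f\,dq/q$ is $\pm\mathrm{id}$, and this does not factor through $X_0(11)$.
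\end{example}

The idea of the construction is to start from a tangent vector $\xi$ of the N\'eron model, and to exponentiate the series $\sum T_n\xi\, q^n/n$. By Ribet's theorem, some multiple of the resulting map from the upper half-plane to $J(\C)$ is invariant under $\G_0(D)$. By an argument of Honda \cite{Honda}, the map itself has integral $q$-expansions. The unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT} then forces it to be invariant under $\G_1(D)$. We carry this out in Section \ref{sParam}, for any abelian variety with a suitable Hecke action; the main result there is Theorem \ref{thmLie}. Note that we use the existence of Ribet's isogeny, and that our description of it is by power series. We do not obtain a moduli interpretation.

Once homomorphisms are tangent vectors, finding small ones is a problem in the geometry of numbers. It reduces to a lower bound for the Petersson norm of integral forms, which comes from Arakelov theory. In this way we show that
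\begin{itemize}
\item $\Hom(J_0(N),J_0^D(M))$ has a basis, and contains a surjective element, induced by correspondences of degrees $O_\eps(M^6N^{7+\eps})$ (see Theorem \ref{thmPoly} and Corollary \ref{corCorr});
\item if $A$ is a simple new factor of $J_0(N)$ whose endomorphism ring is a maximal order, then $\prod_{p}\#\Phi_p(A)\leq N^{\kappa\dim A}$, where $\Phi_p(A)$ is the component group at $p$ and $\kappa$ is an absolute constant (see Theorem \ref{thmComp}).
\end{itemize}

The second statement is proved in Section \ref{sComp}. For elliptic curves it is due to Pasten \cite{Pasten}, who deduced it from the comparison of modular degrees by Ribet and Takahashi \cite{RT}. That comparison involves the cokernel of the map on component groups induced by an optimal quotient. Papikian and Rabinoff \cite{PR} showed that for a Jacobian with toric reduction this cokernel can be non-trivial, but that its order divides the number of roots of unity in the local field. We do not address their question of whether it vanishes for Shimura curves. A version of their bound turns out to be enough, in every dimension.

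\section{N\'eron models}

This section fixes notation and records the facts about N\'eron models that we use; see \cite{NM} for the general theory.

\begin{prg}
Abelian varieties and their homomorphisms are defined over $\Q$, unless we say otherwise. We write $\Hom^0=\Hom\otimes\Q$. The N\'eron model $\sA$ of $A$ over $\Z$ is quasi-projective \cite[Thm. 6.4/1]{NM}. Its Lie algebra $\Lie(\sA)$ is a lattice in $\Lie(A)$. The dual lattice $\Omega(\sA)$ consists of the \textit{N\'eron differentials}, and we denote the pairing by $\angles{\omega,\xi}$. We identify the holomorphic differentials on a curve with those on its Jacobian.
\end{prg}

\begin{prg}\label{prgLog}
Let $\hat\sA$ be the completion of $\sA$ along the zero section, with coordinates $x=(x_1,\dots,x_d)$. Its logarithm takes values in $\Lie(A)$, and its partial derivatives have integral coefficients. By Euler's identity,
$$
\log(x)=\sum_{k\geq 1}\ell_k(x)/k,
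$$
where $\ell_k$ is homogeneous of degree $k$ with coefficients in $\Lie(\sA)$. Hence for each prime $p$ the series $p^{-1}\log(px)$ is $p$-integral, and so is its inverse.

A \textit{$p$-integral curve} is a point $\gamma(q)$ of $\hat\sA$ with coordinates in $q\Z_p[\![q]\!]$. Put $\Lie_p=\Lie(\sA)\otimes\Z_p$. By what was just said, $\log$ is a bijection from the $p$-integral curves which vanish modulo $p$ onto $pq\,\Lie_p[\![q]\!]$.
\end{prg}

The next lemma is essentially due to Honda \cite{Honda}; cf.\ also \cite{DN}. We include the proof, since we need it for every $p$ and for arbitrary endomorphism rings.

\begin{lem}\label{lemHonda}
Let $T\in\End(A)$ and $\epsilon\in\{0,1\}$. Assume that the Frobenius endomorphism $\Fr$ of the identity component of $\sA_{\F_p}$ satisfies $p-T\,\Fr+\epsilon\,\Fr^2=0$. Then $\la\in q(\Lie(A)\otimes\Q_p)[\![q]\!]$ is the logarithm of a $p$-integral curve if and only if
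\begin{equation}\label{eqHonda}
\la(q)-p^{-1}T\la(q^p)+\epsilon p^{-1}\la(q^{p^2})\in\Lie_p[\![q]\!].
\end{equation}
\end{lem}
\begin{proof}
Let $\gamma$ be a $p$-integral curve. Modulo $p$ we have $\gamma(q^p)=\Fr(\gamma(q))$. So the curve $p\gamma(q)-T\gamma(q^p)+\epsilon\gamma(q^{p^2})$, formed with the group law of $\hat\sA$, vanishes modulo $p$. By (\ref{prgLog}), $\log\gamma$ satisfies \eqref{eqHonda}.

Conversely, let $\la\neq 0$ satisfy \eqref{eqHonda}, and let $cq^n$ be its lowest term. This is also the lowest term of \eqref{eqHonda}, so $c\in\Lie_p$. There is therefore a $p$-integral curve whose logarithm has lowest term $cq^n$. Subtract this logarithm from $\la$ and repeat. The curves so obtained tend to zero $q$-adically, and their sum has logarithm $\la$.
\end{proof}

\begin{prg}\label{prgMonodromy}
Assume $A$ has semi-stable reduction at $p$. Let $\cX_p(A)$ be the character group of the maximal torus of $\sA_{\bar\F_p}$, and let $\Phi_p(A)$ be the group of connected components of $\sA_{\bar\F_p}$. Write $\cX^\ast=\Hom(\cX,\Z)$. Grothendieck's monodromy pairing gives a functorial exact sequence \cite[(11.5)]{SGA7}
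\begin{equation}\label{eqMonodromy}
0\to\cX_p(A^\vee)\xrightarrow{u_A}\cX_p(A)^\ast\to\Phi_p(A)\to 0.
\end{equation}
If the reduction is toric, then over $\Q_p$ the variety $A$ is the rigid-analytic quotient of a torus $\fT_A$ with character group $\cX_p(A)$ by the lattice $\cX_p(A^\vee)$; see \cite[$\S$3]{PR}. This gives a functorial exact sequence of $\Gal(\bar\Q_p/\Q_p)$-modules
\begin{equation}\label{eqTorsion}
0\to(\fT_A)_\tors\to A_\tors\to\cX_p(A^\vee)\otimes\Q/\Z\to 0,
\end{equation}
whose last term is unramified.
\end{prg}

\section{Modular parametrizations and tangent vectors}\label{sParam}

In this section $N=DM$ is square-free, and there is no condition on the number of prime factors of $D$. Put $N'=DM^2$.

\begin{prg}\label{prgModular}
Let $\cH$ be the upper half-plane and $q=e^{2\pi iz}$. For $X_1(n)$ we use the model which classifies elliptic curves with an embedding of $\mu_n$. For $n\geq 5$ it extends to a smooth curve over $\Z$, on which the cusp $\infty$ is a section with formal parameter $q$; see \cite[$\S\S$9.3, 12.3]{DI}. We map modular curves to their Jacobians by sending $\infty$ to $0$, and we identify a cusp form $h$ of weight $2$ with the differential $h\,dq/q$.

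Let $f=\sum a_nq^n$ be a newform of weight $2$ for $\G_0(L)$, where $D\mid L\mid N$. Let $A_f$ be the corresponding optimal quotient of $J_0(L)$. It is simple, $\End^0(A_f)$ is the totally real field $K_f=\Q(a_n)$, and $\Lie(A_f)$ is a line over $K_f$. Non-conjugate newforms give non-isogenous varieties, and $A_f$ occurs once in $J_1(L)$; see \cite{RibetTwists}. For $p\nmid M$ put $\epsilon_p=0$ if $p\mid D$, and $\epsilon_p=1$ otherwise. On the identity component of the reduction of $A_f$ modulo $p$ we have
\begin{equation}\label{eqES}
p-a_p\Fr+\epsilon_p\Fr^2=0.
\end{equation}
For $p\nmid N$ this is the Eichler--Shimura relation. For $p\mid D$ it expresses that the reduction is a torus on which $\Fr=pa_p$, with $a_p=\pm1$; see \cite[$\S$3]{RibetLL}.
\end{prg}

\begin{prg}\label{prgType}
Let $\T$ be the polynomial ring over $\Z$ on symbols $T_p$, $p\nmid M$. Define $T_n\in\T$ by
$$
\sum_{n\geq1}T_nn^{-s}=\prod_{p\nmid M}\big(1-T_pp^{-s}+\epsilon_pp^{1-2s}\big)^{-1}.
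$$
In particular $T_n=0$ if $\gcd(n,M)>1$. The ring $\T$ acts on $A_f$ by $T_p\mapsto a_p$. We say that an abelian variety with an action of $\T$ is \textit{of type $(D,M)$} if it is $\T$-equivariantly isogenous to a product of varieties $A_f$ as above. Homomorphisms between such varieties commute with $\T$. The relation \eqref{eqES}, with $T_p$ in place of $a_p$, holds for each of them, because the endomorphism ring of a semi-abelian variety is torsion-free.

For $A$ of type $(D,M)$ and $\xi\in\Lie(A)$, put
$$
\la_\xi(q)=\sum_{n\geq1}\frac{T_n\xi}{n}\,q^n.
$$
\end{prg}

\begin{lem}\label{lemRational}
There is a unique $\psi_\xi\in\Hom^0(J_0(N'),A)$ such that, for all $\omega\in\Omega(\sA)$,
\begin{equation}\label{eqPullback}
\psi_\xi^\ast\omega=\sum_{n\geq1}\angles{\omega,T_n\xi}\,q^n\,\frac{dq}{q}.
\end{equation}
If $A'$ is also of type $(D,M)$ and $u\in\Hom^0(A,A')$, then $u\circ\psi_\xi=\psi_{u\xi}$.
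\end{lem}
\begin{proof}
Uniqueness is clear, and it implies the last claim. For existence we may assume $A=A_f$. Let $\pi:J_0(L)\to A_f$ be the quotient map, and let $\xi_0$ be the image of the tangent vector $d/dq$ at $\infty$. The $n$-th coefficient of a cusp form is the first coefficient of its image under the $n$-th Hecke operator, so $\pi^\ast\omega=\sum\angles{\omega,a_n\xi_0}q^n\,dq/q$. In particular $\xi_0\neq0$, and $\xi=t\xi_0$ for some $t\in K_f$.

Let $\sum b_dd^{-s}$ be the product of the inverse Euler factors of $L(f,s)$ at the primes dividing $M$. If $b_d\neq0$ then $dL\mid N'$, so $z\mapsto dz$ defines a morphism $\beta_d:X_0(N')\to X_0(L)$. Now take $\psi_\xi=t\sum_d d^{-1}b_d\,\pi\circ\beta_{d\ast}$.
\end{proof}

\begin{lem}\label{lemIntegral}
If $\xi\in M\cdot\Lie(\sA)$, then $\la_\xi$ is the logarithm of a point of $\hat\sA$ with coordinates in $q\Z[\![q]\!]$.
\end{lem}
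\begin{proof}
The point $\exp(\la_\xi)$ has coordinates in $q\Q[\![q]\!]$, and we check that they are $p$-integral for each $p$. If $p\mid M$, then only indices prime to $p$ occur in $\la_\xi$. So $\la_\xi\in pq\,\Lie_p[\![q]\!]$, and (\ref{prgLog}) applies. If $p\nmid M$, then the definition of the $T_n$ gives
$$
\la_\xi(q)-p^{-1}T_p\la_\xi(q^p)+\epsilon_pp^{-1}\la_\xi(q^{p^2})=\sum_{p\nmid n}\frac{T_n\xi}{n}\,q^n,
$$
and Lemma \ref{lemHonda} applies.
\end{proof}

\begin{thm}\label{thmCDT}
Let $h$ be a holomorphic modular form of integral weight for a subgroup of finite index in $\SL_2(\Z)$. If the expansion of $h$ at $\infty$ lies in $\Z[\![q]\!]$, then $h$ is a modular form for a congruence subgroup.
\end{thm}
\begin{proof}
This is the main theorem of \cite{CDT}.
\end{proof}

We also write $\psi_\xi$ for the composite of $\psi_\xi$ with the projection $J_1(N')\to J_0(N')$.

\begin{thm}\label{thmLie}
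Let $A$ be of type $(D,M)$.
\begin{enumerate}
\item If $\xi\in M\cdot\Lie(\sA)$, then $\psi_\xi\in\Hom(J_1(N'),A)$. On $X_1(N')(\C)$ it is given by $z\mapsto\exp_A\big(\la_\xi(e^{2\pi iz})\big)$.
\item For such $\xi$ and any prime $r\nmid N$, we have $(T_r-r-1)\psi_\xi\in\Hom(J_0(N'),A)$.
\item If $M=1$, then $\xi\mapsto\psi_\xi$ is an isomorphism
$$
\Lie(\sA)\xrightarrow{\ \sim\ }\Hom(J_1(D),A).
$$
\end{enumerate}
\end{thm}
\begin{proof}
Define $\phi:\cH\to A(\C)$ by the formula in (1). By \eqref{eqPullback}, $\la_\xi$ is the integral of a vector of cusp forms for $\G_0(N')$, and its periods are given by
$$
\psi_{\xi\ast}:H_1(X_0(N'),\Z)\to H_1(A,\Q).
$$
Hence $\phi(\gamma z)=\phi(z)+\chi(\gamma)$ for $\gamma\in\G_0(N')$, where $\chi$ is the reduction of $\psi_{\xi\ast}$ modulo $H_1(A,\Z)$. The group $\G=\ker\chi$ has finite index. It contains $-1$ and all unipotent elements of $\G_0(N')$, since these have trivial class in $H_1(X_0(N'),\Z)$. The map $\phi$ extends to a morphism on the compact modular curve attached to $\G$.

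We claim that $\G$ is a congruence subgroup. Embed $\sA$ in a projective space over $\Z$. After an integral linear change of coordinates, the zero section is $(1:0:\dots:0)$. The affine coordinates $y_i$ are then regular along the whole zero section, so by Lemma \ref{lemIntegral} the modular functions $h_i=y_i\circ\phi$ for $\G$ have expansions in $\Z[\![q]\!]$. Each $h_i$ is algebraic over $\C(j)$ and has rational coefficients, so it is algebraic over $\Q(j)$. Choose a non-zero $P\in\Z[j]$ such that all $Ph_i$ are integral over $\Q[j]$. They are then holomorphic on $\cH$. For large $k$, the products $\Delta^kPh_i$ with the discriminant form $\Delta$ are holomorphic modular forms for $\G$ with expansions in $\Z[\![q]\!]$. By Theorem \ref{thmCDT} the $h_i$, and hence $\phi$, are invariant under a congruence subgroup. This proves the claim.

By Wohlfahrt's theorem \cite{Wohlfahrt}, a congruence subgroup which contains $-1$ and all $\SL_2(\Z)$-conjugates of $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$ contains $\G(n)$. So $\G$ contains $\G(N')$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, which generate $\G_1(N')$. Thus $\psi_\xi$ is a homomorphism on $J_1(N')_\C$. It is defined over $\Q$ because a multiple of it is. This proves (1).

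We have shown that $\chi$ factors through the cokernel of $H_1(X_1(N'),\Z)\to H_1(X_0(N'),\Z)$. This cokernel is dual to the Shimura subgroup, so it is killed by $T_r-r-1$; see \cite{LO}. Since $\psi_\xi$ commutes with $T_r$, we get (2).

Let $M=1$ and $A\neq0$, so that $D\geq 11$. For $\psi\in\Hom(J_1(D),A)$, let $\partial\psi$ be the image of $d/dq$ under $X_1(D)\to J_1(D)\to A$. This morphism extends to the smooth model in (\ref{prgModular}) by the N\'eron mapping property, so $\partial\psi\in\Lie(\sA)$. By \eqref{eqPullback}, $\partial\psi_\xi=\xi$. Hence $\partial$ is surjective. Its source and target are free of the same rank by (\ref{prgModular}), so it is bijective.
\end{proof}

\begin{rem}
For an elliptic curve $A$, part (3) says that some parametrization by $X_1(D)$ pulls back a N\'eron differential to the newform. This is Stevens' conjecture \cite{Stevens}, which is known for semi-stable curves; see \cite{Ces}. What matters for us is that $A$ need not be given as a quotient of a modular Jacobian, and that $\Lie(\sA)$ need not be a cyclic Hecke module.
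\end{rem}

\begin{prg}\label{prgCover}
Let $A$ be of type $(D,1)$, and let $\psi_1,\dots,\psi_d$ be a basis of $\Hom(J_1(D),A)$. Their sum $J_1(D)^d\to A$ is surjective, by Theorem \ref{thmLie}(3). Dividing by the identity component of its kernel, we obtain an isogeny $\tilde A\to A$ through which every $\psi_i$ factors. It identifies $H_1(\tilde A,\Z)$ with
$$
\La(A):=\sum_{\xi\in\Lie(\sA)}\psi_{\xi\ast}H_1(X_1(D),\Z)\subset H_1(A,\Z).
$$
This lattice is stable under $\End(A)$. So $\End(A)$ acts on $\tilde A$, and $\tilde A$ is of type $(D,1)$.
\end{prg}

\begin{cor}\label{corEtale}
The isogeny $\tilde A\to A$ induces an isomorphism $\Lie(\tilde\sA)\cong\Lie(\sA)$. If $A'$ is also of type $(D,1)$, then
$$
\Hom(\tilde A,\tilde A')=\Hom_\T(\Lie(\sA),\Lie(\sA')).
$$
\end{cor}
\begin{proof}
By construction $\Hom(J_1(D),\tilde A)=\Hom(J_1(D),A)$, so the first claim follows from Theorem \ref{thmLie}(3). By (\ref{prgModular}), a $\T$-linear map $\Lie(\sA)\to\Lie(\sA')$ comes from a unique $u\in\Hom^0(A,A')$. Since $u\circ\psi_\xi=\psi_{u\xi}$, we have $u\La(A)\subset\La(A')$. The opposite inclusion follows from the first claim.
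\end{proof}

\section{Jacobians of Shimura curves}\label{sShimura}

In this section we answer Question \ref{qMain}. We assume that $D>1$ has an even number of prime factors.

\begin{prg}\label{prgShimura}
Put $X=X_0^D(M)$ and $J=J_0^D(M)$. Let $g$ be the genus of $X$, and assume $g>0$. Let $T_p$ act on $J$ as the Hecke operator if $p\nmid N$, and as the Atkin--Lehner involution if $p\mid D$. Then $J$ is of type $(D,M)$, by the Jacquet--Langlands correspondence and \cite{RibetIsog} (or \cite{Faltings}).

Let $\cO_B$ be a maximal order in the quaternion algebra of discriminant $D$. Let $\sX$ be the stack over $\Z$ of abelian surfaces with a special action of $\cO_B$, and let $\mathrm{pr}:\sX_M\to\sX$ be the finite flat cover given by a $\G_0(M)$-structure. Both stacks are proper, regular and semi-stable. The coarse space of $\sX_M$ is a normal semi-stable model of $X$. For $p\mid D$ the reduction of $J$ is toric, and splits over the unramified quadratic extension of $\Q_p$. For all this see \cite{BC} and \cite{Buzzard}.

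Let $\cK$ and $\cK_M$ be the relative dualizing sheaves of $\sX$ and $\sX_M$. The map $\mathrm{pr}$ is \'etale away from $M$. At a generic point of the fibre at $p\mid M$, it is either \'etale or has an inseparable residue extension of degree $p$, in which case its different is $(p)$. Therefore
\begin{equation}\label{eqDifferent}
M\cdot\cK_M\subset\mathrm{pr}^\ast\cK.
\end{equation}
\end{prg}

\begin{lem}\label{lemNeronDiff}
$\Omega(\sJ)=H^0(\sX_M,\cK_M)$.
\end{lem}
\begin{proof}
The identity component of $\sJ$ is $\Pic^0$ of the coarse model \cite[Cor. 9.7/2]{NM}. By duality, $\Omega(\sJ)$ is the module of sections of the dualizing sheaf of that model. On either model, a holomorphic differential on $X$ is a section if and only if it is regular at the generic points of the closed fibres. So it suffices to see that these points have automorphism group $\{\pm1\}$, for then the map to the coarse space is \'etale there.

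We may assume $M=1$. If $p\nmid D$, the generic surface in characteristic $p$ has $\End_{\cO_B}=\Z$. If $p\mid D$, then by the Cherednik--Drinfeld theorem the stabilizer of a component is the unit group of a maximal order $R$ in a definite quaternion algebra split at $p$, acting on $\mathbb P^1$ through $R/pR$. A unit $u\neq\pm1$ generates a maximal quadratic order. Hence $u\notin\Z+pR$, and $u$ acts non-trivially.
\end{proof}

\begin{prg}
Let $M=1$. By \cite[Prop. 3.2]{KRY1}, $\cK$ is isomorphic to the dual of $\wedge^2\Lie$ of the universal surface. The isomorphism is unique up to sign, and we fix it. Let $F$ be a number field, $\sS\in\sX(\cO_F)$ and $\nu\in\wedge^2\Lie(\sS)$. By Lemma \ref{lemNeronDiff}, each $\omega\in\Omega(\sJ)$ has a value $\omega(\sS,\nu)\in\cO_F$. Define $\xi(\sS,\nu)\in\Lie(\sJ)$ by
$$
\angles{\omega,\xi(\sS,\nu)}=\Tr_{F/\Q}\big(\omega(\sS,\nu)\big).
$$
\end{prg}

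\begin{thm}\label{thmQM}
Let $J=J_0^D(1)$.
\begin{enumerate}
\item For each pair $(\sS,\nu)$ there is a homomorphism $\psi:J_1(D)\to J$ with
$$
\psi^\ast\omega=\sum_{n\geq 1}\Tr_{F/\Q}\big((T_n\omega)(\sS,\nu)\big)\,q^n\,\frac{dq}{q}\qquad(\omega\in\Omega(\sJ)).
$$
\item These homomorphisms generate the group $\Hom(J_1(D),J)$.
\item Assume the point of $X$ given by $\sS$ is not one of the finitely many zeros of the Hecke eigenforms. Then $\psi$ is surjective for all $\nu$ outside a finite union of proper $\Q$-subspaces. In that case $(T_r-r-1)\psi$ induces a Ribet isogeny, for every prime $r\nmid D$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is Theorem \ref{thmLie}(1) for $\xi=\xi(\sS,\nu)$.

For (2) we must show that the vectors $\xi(\sS,\nu)$ generate $\Lie(\sJ)$. If not, there are a prime $p$ and $\omega\in\Omega(\sJ)\setminus p\,\Omega(\sJ)$ such that all the traces $\Tr_{F/\Q}(\omega(\sS,\nu))$ are divisible by $p$. The fibre $\sX_{\F_p}$ is reduced, so by Lemma \ref{lemNeronDiff} it has a smooth closed point at which $\omega$ does not vanish. This point lifts to a surface over a number field $F$, with good reduction at a place $v$ unramified over $p$. The surface has potentially good reduction everywhere. Adjoining its $\ell$-torsion for two odd primes $\ell\neq p$ keeps $v$ unramified, and gives $\sS\in\sX(\cO_F)$. Since $\omega$ does not vanish modulo $v$, we can choose $\nu$ so that $\omega(\sS,\nu)$ has any given residue at $v$ and is divisible by $p$ at the other places above $p$. For a suitable residue its trace is prime to $p$, a contradiction.

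The map $\psi$ is surjective if $\angles{\omega_f,\xi(\sS,\nu)}\neq0$ for every eigenform $\omega_f\in\Omega(\sJ)\otimes\C$. This number is $\sum_\sigma\omega_f(\sS^\sigma,\nu^\sigma)$, where $\sigma$ runs over the embeddings $F\to\C$. These embeddings are linearly independent, so it is a non-zero $\Q$-linear function of $\nu$. The last claim follows from Theorem \ref{thmLie}(2), because $T_r-r-1$ is an isogeny by the Weil bound.
\end{proof}

For $M>1$, Theorem \ref{thmLie} gives explicit homomorphisms on $J_0(N')$. The proof of Theorem \ref{thmPoly} will show that their composites with degeneracy maps span $\Hom^0(J_0(N),J)$.

\begin{prg}
For a holomorphic differential on a compact Riemann surface put $\|\omega\|^2=\frac i2\int\omega\wedge\bar\omega$. We give the Lie algebra of the Jacobian the dual norm. For a homomorphism $\psi$ of Jacobians, let $\|\psi\|$ be the operator norm of $\psi^\ast$. Using the principal polarizations we can form $\psi\psi^\vee$, and its eigenvalues lie in $[0,\|\psi\|^2]$. A morphism of curves of degree $k$ induces homomorphisms of norm at most $\sqrt k$ in both directions. From now on, implied constants depend at most on $\eps>0$.
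\end{prg}

\begin{prg}\label{prgArakelov}
Give $\cK$ the metric $|dz|=2\,\mathrm{Im}(z)$. We need two facts about it.

First, the Kodaira--Spencer map identifies the square of the Hodge bundle, with its Faltings metric, isometrically with $D\cdot\cK^{\otimes2}$; see \cite[Thm. 1.1]{YuanKS}. So the height of an algebraic point of $\sX$ with respect to $\cK$ is the stable Faltings height of the corresponding surface plus $\frac12\log D$. Faltings heights of abelian surfaces are bounded below \cite{Faltings}. Hence
\begin{equation}\label{eqPoints}
h_\cK(x)\geq\tfrac12\log D-O(1)\qquad\text{for all }x\in\sX(\bar\Q).
\end{equation}

Second, the arithmetic self-intersection number of $\cK$ was computed by Kudla, Rapoport and Yang \cite{KRY2}. In the normalization of \cite[Thm. 1.1]{YuanMH} it is
\begin{equation}\label{eqVolume}
\frac{\cK\cdot\cK}{2\deg\cK_\Q}=-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_{p\mid D}\frac{3p-1}{4(p-1)}\log p.
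\end{equation}
\end{prg}

A polynomial lower bound of the following kind was first obtained by Pasten \cite{Pasten}, who used Heegner points.

\begin{prop}\label{propLower}
Every non-zero $\omega\in\Omega(\sJ)$ satisfies $\|\omega\|^2\gg N^{-1-\eps}$.
\end{prop}
\begin{proof}
By Lemma \ref{lemNeronDiff} and \eqref{eqDifferent}, $s=M\omega$ is a section of $\cL=\mathrm{pr}^\ast\cK$. Let $\mu$ be the hyperbolic measure on $X(\C)$, normalized to have mass one. The curvature of $\cL$ is $\deg(\cL_\Q)\mu$, so
$$
\cL\cdot\cL=h_\cL(\mathrm{div}\,s)-\deg(\cL_\Q)\int\log|s|\,d\mu.
$$
The vertical part of $\mathrm{div}\,s$ has non-negative height, since the Hodge bundle is nef on each fibre. The horizontal part has degree $\deg\cL_\Q$, and we apply \eqref{eqPoints} to it. The quotient \eqref{eqVolume} does not change when $\cK$ is replaced by $\cL$. Therefore
$$
\int\log|s|\,d\mu\geq-\log D-\sum_{p\mid D}\frac{\log p}{p-1}-O(1).
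$$
By Jensen's inequality, $\int|\omega|^2d\mu\gg N^{-2-\eps}$. Up to an absolute constant, $\|\omega\|^2$ is the product of this integral and the hyperbolic area $\frac\pi3\prod_{p\mid D}(p-1)\prod_{p\mid M}(p+1)\gg N^{1-\eps}$.
\end{proof}

\begin{thm}\label{thmPoly}
The group $\Hom(J_0(N),J_0^D(M))$ has a basis whose elements satisfy
$$
\|\psi\|\ll M^3N^{3+\eps}.
$$
It also contains a surjective homomorphism satisfying this bound.
\end{thm}
\begin{proof}
By \cite{Ban}, the last successive minimum of a lattice of rank $g$ is at most $g$ divided by the first minimum of the dual lattice. We have $g\ll N^{1+\eps}$. So by Proposition \ref{propLower}, $\Lie(\sJ)$ contains $g$ independent vectors of norm $\ll N^{3/2+\eps}$. Apply $M(T_r-r-1)$ to them, where $r\ll\log N$ is the least prime not dividing $N$. By Theorem \ref{thmLie}(2), we get a basis $\xi_1,\dots,\xi_g$ of $\Lie(J)$ with
$$
\|\xi_i\|\ll MN^{3/2+\eps},\qquad\psi_{\xi_i}\in\Hom(J_0(N'),J).
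$$

Write $\Omega(\sJ)\otimes\C=\bigoplus_f\Omega_f$ as an orthogonal sum of Hecke eigenspaces, indexed by the newforms $f$ of (\ref{prgModular}). Put $f^\circ=\sum_{\gcd(n,M)=1}a_nq^n$. For $\omega=\sum\omega_f$, formula \eqref{eqPullback} reads
\begin{equation}\label{eqEigen}
\psi_\xi^\ast\omega=\sum_f\angles{\omega_f,\xi}f^\circ.
\end{equation}
By Rankin's formula, the inner product of two cusp forms $\sum c_nq^n$ and $\sum c_n'q^n$ on $X_0(N')$ is a fixed multiple of the residue of $\sum c_n\bar c_n'n^{-s}$ at $s=2$. So on $X_0(N')$ the inner product of $f^\circ$ with $f$ equals $\|f^\circ\|^2$. In particular it is non-zero, and $\|f^\circ\|^2\leq\|f\|^2\ll N'^{\,1+\eps}$, by the standard upper bound for the norm of a newform \cite[$\S$5.12]{IK}. The $f^\circ$ are mutually orthogonal, so \eqref{eqEigen} gives $\|\psi_{\xi_i}\|\ll M^{3/2}N^{2+\eps}$.

For $D\mid L$ and $dL\mid N$, let $\alpha_L:X_0(N')\to X_0(L)$ and $\beta_{d,L}:X_0(N)\to X_0(L)$ be given by $z\mapsto z$ and $z\mapsto dz$. Their degrees are $\ll M^{2+\eps}$ and $\ll M^{1+\eps}$. So the homomorphisms
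\begin{equation}\label{eqSpan}
\psi_{\xi_i}\circ\alpha_L^\ast\circ(\beta_{d,L})_\ast:J_0(N)\to J
\end{equation}
have norm $\ll M^3N^{2+\eps}$.

We claim that they span $\Hom^0(J_0(N),J)$. Pull-back of differentials embeds $\Hom(J_0(N),J)\otimes\C$ in $\bigoplus_f\Hom_\C(\Omega_f,V_f)$, where $V_f$ is spanned by the forms $\beta_{d,L}^\ast f$ and $L$ is the level of $f$. Fix $f$. The trace of $f^\circ$ along $\alpha_L$ is $cf$, by multiplicity one, and $c\neq0$ because $f^\circ$ is not orthogonal to $f$. Replace $\xi_i$ in \eqref{eqSpan} by a complex linear combination $\xi$ which vanishes on all $\Omega_{f'}$ with $f'\neq f$. By \eqref{eqEigen}, the pull-back becomes $\omega\mapsto c\angles{\omega_f,\xi}\beta_{d,L}^\ast f$. These maps span $\Hom_\C(\Omega_f,V_f)$, which proves the claim.

A lattice of rank $k$ with $k$ independent vectors of norm at most $B$ has a basis of norm at most $kB$. Here $k\ll N^{1+\eps}$, so the first assertion follows. Finally, let $\psi$ be a linear combination of the maps \eqref{eqSpan} with coefficients $m_i$. The determinant of $\psi\psi^\vee$ on $\Lie(J)$ is a polynomial of degree $2g$ in the $m_i$. It is non-zero, because a surjective homomorphism exists. So it does not vanish at some point with integers $m_i\geq0$ and $\sum m_i\leq2g$, and the corresponding $\psi$ is surjective.
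\end{proof}

\begin{cor}\label{corCorr}
Each homomorphism in Theorem \ref{thmPoly} is induced by an effective divisor on $(X_0(N)\times X)_{\bar\Q}$ of degree $g$ over $X_0(N)$ and of degree $\ll M^6N^{7+\eps}$ over $X$. There is a Ribet isogeny of degree $N^{O(g)}$.
\end{cor}
\begin{proof}
Choose a non-special class $e\in\Pic^g(X_{\bar\Q})$. Pull back the theta divisor of $\Pic^{g-1}(X)$ by $(x,x')\mapsto e+\psi([x]-[\infty])-[x']$. The fibre of the resulting divisor over a general $x$ is the effective divisor in the class $e+\psi([x]-[\infty])$. So the divisor induces $\psi$, and has degree $g$ over $X_0(N)$. Its degree over $X$ is the degree on $X_0(N)$ of the pull-back of the principal polarization. This is the trace of $\psi\psi^\vee$ on $\Lie(J)$, which is at most $g\|\psi\|^2$.

If $\psi$ is surjective, it induces a Ribet isogeny through which $\psi\psi^\vee$ factors. The degree of that isogeny is at most $\deg(\psi\psi^\vee)\leq\|\psi\|^{4g}$.
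\end{proof}

\begin{rem}
Let $M=1$, and regard $\psi_\xi$ as an element of $\Hom^0(J_0(D),J)$. By \eqref{eqEigen}, the eigenvalue of $\psi_\xi\psi_\xi^\vee$ at $f$ is $|\angles{\omega_f,\xi}|^2\|f\|^2/\|\omega_f\|^2$. When $\xi$ comes from CM points, numbers of this shape are related to central $L$-values by Waldspurger's formula. Prasanna \cite{Prasanna} used that relation to study the integrality of the ratio of Petersson norms.
\end{rem}

\section{Component groups of modular abelian varieties}\label{sComp}

We now apply Corollary \ref{corEtale} and Theorem \ref{thmPoly} to component groups.

\begin{prg}
Let $f$ be a newform of weight $2$ for $\G_0(N)$, with $N$ square-free. Let $\cO$ be the ring of integers of $K_f$. Let $A$ be isogenous to $A_f$, with $\End(A)=\cO$; such a variety always exists. It is of type $(N,1)$, has toric reduction at each $p\mid N$, and has conductor $N^{\dim A}$. The same holds for $A^\vee$. For an ideal $\fa$ of $\cO$, the module $A[\fa]$ is free of rank two over $\cO/\fa$, and the determinant of the Galois action on it is the cyclotomic character.

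Let $r$ be the least prime not dividing $N$, and put $\eta=a_r-r-1\in\cO$. This element is non-zero, and all its conjugates are $O(\log N)$.
\end{prg}

\begin{thm}\label{thmComp}
There is an absolute constant $\kappa$ such that
$$
\prod_{p\mid N}\#\Phi_p(A)\leq N^{\kappa\dim A}.
$$
\end{thm}

The proof occupies the rest of this section. The first lemma takes the place of Mazur's bound for rational isogenies of elliptic curves.

\begin{lem}\label{lemCyclic}
Let $G\subset A(\bar\Q)$ be a finite Galois-stable $\cO$-submodule which contains $A[\fl]$ for no prime $\fl$ of $\cO$. Then $\eta^4G=0$.
\end{lem}
\begin{proof}
We first show that $\eta^2$ kills the kernel $C$ of $\tilde A\to A$. By Corollary \ref{corEtale}, this isogeny is an isomorphism on the Lie algebras of the N\'eron models, hence on their formal groups. So $C$ contains no $\tilde A[\fl]$, and at every prime it meets the formal group trivially. The $\fl$-primary part $C_\fl$ is therefore isomorphic to $\cO/\fl^e$ for some $e$, and Galois acts on it by a character $\theta$.

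Let $\ell$ be the prime below $\fl$, and let $\sigma$ lie in an inertia group at a prime $p$. If $p\neq\ell$, then $(\theta(\sigma)-1)^2=0$ by semi-stability. If $p=\ell$, then $\sigma-1$ maps the $\ell$-power torsion into the formal group; for $\ell\mid N$ this follows from \eqref{eqTorsion}. So in this case $\theta(\sigma)=1$. The inertia groups generate $\Gal(\bar\Q/\Q)$, hence $\theta\equiv1$ modulo $\fl^{\lceil e/2\rceil}$. Reduction modulo $r$ is injective on $C_\fl$, so \eqref{eqES} gives $r-a_r\theta(\mathrm{Frob}_r)+\theta(\mathrm{Frob}_r)^2=0$. Thus $\eta\in\fl^{\lceil e/2\rceil}$, and we have shown that
$$
\eta^2H_1(A,\Z)\subset\La(A)\subset H_1(A,\Z).
$$

The same holds for $A'=A/G$. Let $u:A\to A'$ be the quotient map, and write $u\,\Lie(\sA)=\fa\,\Lie(\sA')$ with $\fa$ an ideal of $\cO$. By Lemma \ref{lemRational}, $u\La(A)=\fa\La(A')$. Hence
$$
\eta^2\fa\,H_1(A',\Z)\subset uH_1(A,\Z)\subset\eta^{-2}\fa\,H_1(A',\Z).
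$$
By the assumption on $G$, the middle term lies in no $\fl H_1(A',\Z)$. So $\fa$ divides $\eta^2$, and $\eta^4$ kills $H_1(A',\Z)/uH_1(A,\Z)\cong G$.
\end{proof}

\begin{prg}\label{prgIdeals}
We need the degree formula of Ribet and Takahashi \cite{RT} with ideals in place of integers. For optimal quotients, formulas of this kind are in \cite{CS} and \cite[$\S$3]{PR}, and the comparison of degrees in higher dimension is studied in \cite{Hamidi}.

Let $J=J_0^D(M)$ with $DM=N$, where we now allow $J_0^1(N)=J_0(N)$. Let $p\mid N$. Put $H=\Hom(J,A)$. Let $Y$ be the group of homomorphisms $\cX_p(A)\to\cX_p(J)$ which commute with the $T_n$ for $n$ prime to $N$. By multiplicity one, $H$ and $Y$ are invertible $\cO$-modules. So are $\Hom(A^\vee,A)$, $\cX_p(A)$ and $\cX_p(A^\vee)$. Define ideals of $\cO$ as follows.
\begin{enumerate}
\item $\Phi_p(A)\cong\cO/\fc_p$; cf.\ \eqref{eqMonodromy}.
\item The maps $\pi\pi^\vee$, $\pi\in H$, generate $\fd(J)\cdot\Hom(A^\vee,A)$.
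\item The image of $H\to Y$, $\pi\mapsto\pi^\ast$, is $\fj_p(J)\cdot Y$.
\item The maps $y^t u_Jy$, $y\in Y$, generate $\fe_p(J)\cdot\Hom_\cO(\cX_p(A),\cX_p(A)^\ast)$, where $y^t$ is the transpose of $y$.
\item The image of $\Hom(A^\vee,A)$ in $\Hom_\cO(\cX_p(A),\cX_p(A^\vee))$ is $\fn$ times that module.
\end{enumerate}
The maps in (4) are $\cO$-linear, because the $T_n$ with $n$ prime to $N$ are self-adjoint and span $K_f$. Invertible modules are locally isomorphic, so $\fe_p(J)$ depends only on the $f$-isotypic sublattice of $\cX_p(J)$, with its pairing and Hecke action.

The ideal $\fn$ does not depend on $p$. Indeed, an isogeny $\vartheta:A^\vee\to A$ is a $K_f$-multiple of a polarization, so it equals its dual. By \eqref{eqTorsion}, the length of $\ker\vartheta$ at each prime of $\cO$ is then twice the length of the cokernel of $\vartheta^\ast:\cX_p(A)\to\cX_p(A^\vee)$.

For $\pi\in H$ we have $(\pi^\ast)^tu_J\pi^\ast=u_A\circ(\pi\pi^\vee)^\ast$, by functoriality. Comparing the modules generated by the two sides, we get
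\begin{equation}\label{eqIdeals}
\fj_p(J)^2\,\fe_p(J)=\fc_p\,\fn\,\fd(J).
\end{equation}
\end{prg}

The ideal $\fj_p(J)$ plays the role of the cokernel of the map on component groups. The first part of the next lemma is the analogue of the bound by roots of unity in \cite{PR}.

\begin{lem}\label{lemCoker}
Keep the notation of $(\ref{prgIdeals})$.
\begin{enumerate}
\item If $p\mid D$ or $N=p$, then $\fj_p(J)$ divides $2(p^2-1)\eta^4$.
\item If $p\mid M$, then $\fc_p$ divides $12\eta\,\fj_p(J)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\fj=\fj_p(J)$. In case (1), $J$ has split toric reduction over the unramified quadratic extension $F$ of $\Q_p$. For $\pi\in H$, the map induced by $\pi^\vee:A^\vee\to J$ on the uniformizing lattices is $\pi^\ast$. It sends $\fj^{-1}\cX_p(A)$ into $\cX_p(J)$. So by \eqref{eqTorsion}, $\pi^\vee$ maps $A^\vee[\fj]$ into $(\fT_J)_\tors$, on which $\Gal(\bar F/F)$ acts by the cyclotomic character $\chi$. Therefore
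$$
(\sigma-\chi(\sigma))A^\vee[\fj]\subset G:=\bigcap_{\pi\in H}\ker\pi^\vee\qquad(\sigma\in\Gal(\bar F/F)).
$$
The group $G$ is a finite $\cO$-module, stable under $\Gal(\bar\Q/\Q)$. It contains no $A^\vee[\fl]$, since otherwise $\fl^{-1}H\subset H$. By Lemma \ref{lemCyclic}, $\eta^4G=0$. Hence $\sigma$ acts as the scalar $\chi(\sigma)$ on $\eta^4A^\vee[\fj]=A^\vee[\fj']$, where $\fj'=\fj/\gcd(\fj,\eta^4)$. Its determinant is also $\chi(\sigma)$, so $\chi(\sigma)\equiv1$ modulo $\fj'$ for all $\sigma$. This means that $\fj'$ divides the number of roots of unity in $F$, which divides $2(p^2-1)$.

In case (2), $\cX_p(J)$ is the group of divisors of degree zero on the supersingular points. The pairing is the restriction of a diagonal pairing on all divisors, whose entries divide $12$; see \cite[$\S$3]{RibetLL} and \cite{Buzzard}. So $12$ times any element of $\cX_p(J)^\ast$ is given by pairing with a divisor. The operator $T_r-r-1$ is self-adjoint and sends every divisor to one of degree zero. Hence $12(T_r-r-1)$ kills $\Phi_p(J)$. On the other hand, the images of the maps $y^t:\cX_p(J)^\ast\to\cX_p(A)^\ast$, $y\in Y$, generate $\cX_p(A)^\ast$, since otherwise $\fl^{-1}Y\subset Y$ for some $\fl$. So the images of the maps $\pi_\ast:\Phi_p(J)\to\Phi_p(A)$, $\pi\in H$, generate $\fj\,\Phi_p(A)$. It follows that $12\eta\,\fj$ kills $\Phi_p(A)$.
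\end{proof}

\begin{proof}[Proof of Theorem \ref{thmComp}]
Put $d=\dim A$. We have $\#\Phi_p(A)=\Nm\,\fc_p$. If $N$ is prime, then both parts of Lemma \ref{lemCoker} apply to $J_0(N)$, and they give the theorem. Otherwise the primes dividing $N$ are covered by at most two divisors $D$ with an even number of prime factors. It suffices to bound $\prod_{p\mid D}\Nm\,\fc_p$ for one such $D$.

Let $N=D_0pp'M_0$, where $p$ and $p'$ are primes and $D_0$ has an even number of prime factors. Put $J=J_0^{D_0}(pp'M_0)$ and $J'=J_0^{D_0pp'}(M_0)$. Ribet's exact sequence
$$
0\to\cX_p(J')\to\cX_{p'}(J)\to\cX_{p'}\big(J_0^{D_0}(p'M_0)\big)^2\to0
$$
commutes with the $T_n$ for $n$ prime to $N$, and its first map preserves the monodromy pairings; see \cite[$\S$4]{RibetLL} for $D_0=1$, and \cite{Buzzard}, \cite{RT} in general. The last term is torsion-free and $f$ does not occur in it. So $\fe_p(J')=\fe_{p'}(J)$, and \eqref{eqIdeals} gives
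$$
\fc_p\,\fc_{p'}=\frac{\fd(J)}{\fd(J')}\cdot\fj_p(J')^2\cdot\Big(\frac{\fc_{p'}}{\fj_{p'}(J)}\Big)^2.
$$
By Lemma \ref{lemCoker}, the last two factors together have norm at most $|\Nm(24p^2\eta^5)|^2$.

Now move the primes of $D$ into the discriminant two at a time, and multiply the resulting inequalities. There are $O(\log N/\log\log N)$ steps, and the conjugates of $\eta$ are $O(\log N)$. Hence
$$
\prod_{p\mid D}\Nm\,\fc_p\leq N^{O(d)}\cdot\frac{\Nm\,\fd(J_0(N))}{\Nm\,\fd(J_0^D(M))},
$$
where $M=N/D$ and the implied constant is absolute.

Let $\psi:J_0(N)\to J_0^D(M)$ be the surjective homomorphism of Theorem \ref{thmPoly}. Composition with $\psi\psi^\vee$ acts on $\Hom(J_0^D(M),A)$ as an element $t\in\cO$, all of whose conjugates lie in $(0,\|\psi\|^2]$. For $\pi\in\Hom(J_0^D(M),A)$ we have $(\pi\psi)(\pi\psi)^\vee=t\,\pi\pi^\vee$. So $t\,\fd(J_0^D(M))\subset\fd(J_0(N))$, and the quotient of norms above is at most $\Nm(t)\leq\|\psi\|^{2d}=N^{O(d)}$.
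\end{proof}

\end{document}
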